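\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, urlcolor=black, citecolor=black, linkcolor=black]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cl}{\mathrm{cl}}
\newcommand{\adj}{\mathrel{\sqcap}}

\begin{document}

\title{Retractions of Dendroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
    The components of the members of an overlapping cover of a continuum form a compact graph.  When the continuum is a dendroid, we show that this graph can be folded onto a finite part of itself.  As a result, every dendroid admits retractions onto finite trees that are arbitrarily close to the identity, which answers a question going back to Knaster.  We deduce that every dendroid is an inverse limit of its own subtrees under retractions, and that hyperspaces, cones and products of dendroids have the fixed point property.
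\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A dendroid is an arcwise connected continuum in which any two subcontinua have connected intersection.  The simplest examples are the finite trees, and the definition is meant to capture those spaces which behave like trees without necessarily being locally connected.  In some respects it is known to succeed.  Borsuk proved in \cite{Borsuk1954} that dendroids have the fixed point property, while Cook proved in \cite{Cook1970} that they are tree-like, i.e.~that they have arbitrarily fine open covers whose nerves are trees.

The trees provided by Cook's theorem lie outside the dendroid, however, and approximation from outside is a rather weak property.  For instance, it does not imply the fixed point property, by \cite{Bellamy1980}.  It is much more useful to approximate a space from within, which leads to the following question.  Given a dendroid $X$ and $\varepsilon>0$, must there be a finite tree $T\subseteq X$ and a retraction of $X$ onto $T$ which moves every point by less than $\varepsilon$?  This goes back to Knaster, who introduced dendroids around 1960, and it has become a central problem in their theory -- see the survey \cite{MartinezMartinez2007}.  Fugate gave a positive answer for fans in \cite{Fugate1971a} and for smooth dendroids in \cite{Fugate1971b}.  A general solution was announced by Cauty in the preprint \cite{Cauty2007}, but to our knowledge neither that argument nor any other has been published, and we make no use of it here.

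The difficulty is that a retraction onto a finite tree has to identify almost all of the arcs running parallel to a given one.  These arcs may stay together for an arbitrarily long time before heading in different directions, and the chosen tree must be able to follow every one of them.  Fans and smooth dendroids come with global structure which organises these choices, but general dendroids do not.

A combinatorial language suited to such problems has emerged from work on the pseudoarc.  Irwin and Solecki described that space in \cite{IrwinSolecki2006} by finite graphs, which correspond to closed covers whose members merely touch.  Barto\v{s}, Bice and Vignati showed in \cite{BaBiVi} and \cite{BaBiVi2} how to work instead with graphs of overlapping covers.  Bice and Malicki then used edge-preserving relations between these graphs to build continuous maps in \cite{BiceMalicki2024}, thereby turning questions about homeomorphisms of the pseudoarc into questions about finite paths.

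In this paper we use graphs of overlapping covers to build retractions and answer Knaster's question positively for all dendroids (Theorem \ref{SmallRetractions}).  Starting from one overlapping cover, we split its members into smaller and smaller clopen pieces.  The limit of the resulting finite graphs is a compact graph whose vertices are actual subcontinua of the dendroid.  The overlaps are essential, as they guarantee that every arc is covered by finitely many vertices, which makes this uncountable graph a tree in the ordinary combinatorial sense.  A small retraction can then be read off from any continuous edge-preserving map onto a finite subgraph which keeps each vertex inside its member of the cover.  We show that if there were no such map then a succession of minimal counterexamples would trace out an infinite ray, which these trees never contain.

While the setting resembles that of \cite{BiceMalicki2024}, no results from there are needed, and the retractions are obtained from just Cook's theorem and elementary topology.  As applications, we represent every dendroid as an inverse limit of its own subtrees (Theorem \ref{InverseLimit}) and establish the fixed point property for hyperspaces, cones and products of dendroids (Theorem \ref{FixedPoints}).

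\section{Graphs, Covers and Components}

\subsection{Preliminaries}

We begin by fixing our terminology for graphs and continua.

\subsubsection{Graphs}

As in \cite{BiceMalicki2024}, the \emph{edge relation} $\sqcap$ of a \emph{graph} $V$ is reflexive and symmetric, although here we allow $V$ to be infinite.  A \emph{walk} of length $n$ is a sequence $v_0,\ldots,v_n$ with $v_k\adj v_{k+1}$, for all $k<n$.  It is a \emph{path} if its vertices are distinct.  A \emph{ray} is an infinite sequence whose initial segments are all paths.  A map $r$ between graphs is \emph{edge-preserving} if
\[v\adj w\qquad\Rightarrow\qquad r(v)\adj r(w).\]

A subset $C$ of a graph is \emph{connected} if any two of its vertices are joined by a walk in $C$.  The maximal connected subsets of $C$ are its \emph{components}.  For subsets of graphs, these two words will always have this combinatorial meaning, even when a topology is present.  We call $S\subseteq C$ \emph{saturated} in $C$ if it is a union of components of $C$, i.e.~if there is no edge between $S$ and $C\setminus S$.  The \emph{branches} of $C$ at a vertex $p\in C$ are the components of $C\setminus\{p\}$.

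A non-empty graph is a \emph{tree} if any vertices $v$ and $w$ are joined by exactly one path, whose set of vertices we denote by $[v,w]$.  For any subset $C$ of a tree,
\[C\text{ is connected}\qquad\Leftrightarrow\qquad\forall v,w\in C\ ([v,w]\subseteq C).\]
In particular, intersections of connected subsets of a tree are connected.

\subsubsection{Continua}\label{Continua}

A \emph{continuum} is a non-empty compact connected metric space, whose metric we denote by $d$.  A \emph{dendroid} is an arcwise connected continuum $X$ such that $M\cap N$ is connected, for all subcontinua $M,N\subseteq X$.  Any two distinct points of $X$ are then the ends of a unique arc, which lies in every subcontinuum containing both points.

By a \emph{subtree} of a dendroid $X$ we mean a subcontinuum which is either a point or a union of finitely many arcs.  We will use the following standard facts (see \cite{Nadler1992} for general background).
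\begin{enumerate}
    \item Any finitely many subtrees of a subcontinuum $M\subseteq X$ are contained in a single subtree of $M$.  Also, every subcontinuum of a subtree is a subtree.
    \item Every subtree $T$ is a contractible polyhedron of dimension at most one and hence an absolute retract.  So any continuous map from a closed subset of a metric space to $T$ extends continuously to the whole space.
    \item Distinct components of a compact metric space are separated by a clopen set.  The quotient space of components is thus compact, Hausdorff and zero dimensional.
\end{enumerate}

\subsection{Stone Trees}

By a \emph{Stone graph} we mean a graph $V$ with a compact Hausdorff zero dimensional topology such that $\sqcap$ is closed in $V\times V$.  We are interested in those for which the topology is able to detect components.

\begin{definition}
    A \emph{Stone tree} is a Stone graph $V$ which is a tree and has the following separation property: whenever $C\subseteq V$ is closed and $v$ and $w$ lie in different components of $C$, some relatively clopen saturated subset of $C$ contains $v$ but not $w$.
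\end{definition}

\begin{proposition}\label{Components}
    Let $N$ be a component of a closed subset $C$ of a Stone tree.
    \begin{enumerate}
        \item\label{ComponentClosed} $N$ is closed.
        \item\label{ComponentNbhd} If $O$ is relatively open in $C$ and $N\subseteq O$ then $N\subseteq S\subseteq O$, for some relatively clopen saturated $S\subseteq C$.
    \end{enumerate}
    Moreover, the closure of any connected subset of a Stone tree is connected.
\end{proposition}

\begin{proof}
    For each $w\in C\setminus N$, take relatively clopen saturated $S_w\subseteq C$ with $N\subseteq S_w$ and $w\notin S_w$.  Then $N=C\cap\bigcap_wS_w$, which proves \eqref{ComponentClosed}.  As $C\setminus O$ is compact, it is already disjoint from the intersection of finitely many of the $S_w$, which proves \eqref{ComponentNbhd}.  Finally, if $A$ is non-empty and connected then the component of $\cl(A)$ containing $A$ is closed, by \eqref{ComponentClosed}, and must therefore be all of $\cl(A)$.
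\end{proof}

\subsection{Component Graphs}

Let us call a finite family $(L_i)_{i\in I}$ of closed subsets of a continuum $X$ an \emph{overlapping cover} if the interiors of the $L_i$ cover $X$.  Its \emph{mesh} is the largest diameter of any $L_i$.  We call it \emph{bipartite} if each $i\in I$ has been given a \emph{colour}, either $0$ or $1$, such that $L_i\cap L_j=\emptyset$ whenever $i$ and $j$ are distinct and have the same colour.

\begin{proposition}\label{CoversExist}
    Every dendroid has bipartite overlapping covers of arbitrarily small mesh.
\end{proposition}

\begin{proof}
    By \cite{Cook1970}, every dendroid has finite open covers $(O_i)_{i\in I}$ of arbitrarily small mesh whose nerves are trees.  Colour the vertices of such a nerve with two colours so that neighbours get different colours.  By normality, we have closed $L_i\subseteq O_i$ whose interiors still form a cover.
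\end{proof}

\begin{definition}
    The \emph{component graph} of an overlapping cover $(L_i)_{i\in I}$ is given by
    \[V=\{\langle i,D\rangle:i\in I\text{ and }D\text{ is a component of the space }L_i\}.\]
    For $v=\langle i,D\rangle$, we write $|v|=D$ and call $\ell(v)=i$ the \emph{label} of $v$.  The edge relation is
    \[v\adj w\qquad\Leftrightarrow\qquad|v|\cap|w|\neq\emptyset.\]
\end{definition}

We topologise $V$ as the disjoint union of the spaces of components of the $L_i$.  So $\ell$ is locally constant and we have continuous maps $\mathsf{q}_i:L_i\rightarrow V$ taking each point to its component.  As
\[{\sqcap}=\bigcup_{i,j\in I}\{\langle\mathsf{q}_i(x),\mathsf{q}_j(x)\rangle:x\in L_i\cap L_j\}\]
is compact, $V$ is a Stone graph.  It can also be viewed as the inverse limit of the finite graphs of all the covers obtained by partitioning each $L_i$ into relatively clopen pieces.  For any $C\subseteq V$, let
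\[|C|=\bigcup_{v\in C}|v|=\bigcup_{i\in I}\mathsf{q}_i^{-1}[C].\]
Note that $|C|$ is closed whenever $C$ is.

For the remainder of this subsection we assume that
\begin{center}
    \textbf{$V$ is the component graph of\\ a bipartite overlapping cover of a dendroid $X$.}
\end{center}
Give each vertex the colour of its label and let $X^c$ be the union of the $L_i$ of colour $c$.  As this is a finite disjoint union of closed sets, the vertices of colour $c$ correspond exactly to the components of $X^c$.  In particular, distinct adjacent vertices have different colours.

\begin{proposition}\label{ArcsFinite}
    Every subtree of $X$ is contained in $|F|$, for some finite $F\subseteq V$.  Moreover, $V$ is connected.
\end{proposition}

\begin{proof}
    As the interiors of the $L_i$ cover $X$, any arc can be divided into finitely many consecutive subarcs, each lying in some $L_i$ and hence in $|u|$, for some $u\in V$.  This proves the first statement.  Consecutive subarcs share a point, so these vertices form a walk.  For any non-adjacent $v,w\in V$, we can apply this to an arc from a point of $|v|$ to a point of $|w|$ to obtain a walk from $v$ to $w$.
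\end{proof}

Let us call $x\in X$ a \emph{private point} of $v$ if $v$ is the only vertex with $x\in|v|$.

\begin{lemma}\label{Private}
    If $v_0,\ldots,v_n$ is a path in $V$ and $M\subseteq X$ is a continuum meeting both $|v_0|$ and $|v_n|$ then $M$ contains a private point of $v_k$ whenever $0<k<n$.
\end{lemma}

\begin{proof}
    The set $N=M\cup\bigcup_{j\neq k}|v_j|$ is a continuum, so $N\cap|v_k|$ is connected.  It meets both $|v_{k-1}|$ and $|v_{k+1}|$, which are distinct components of $X^c$, where $c$ is the colour opposite to that of $v_k$.  We must therefore have some $x\in(N\cap|v_k|)\setminus X^c$.  No vertex of colour $c$ contains $x$, and $v_k$ is the only vertex of the other colour that does.  Thus $x$ is a private point of $v_k$.  In particular, $x\notin|v_j|$ for $j\neq k$ and hence $x\in M$.
\end{proof}

\begin{theorem}\label{ComponentTree}
    $V$ is a Stone tree.
\end{theorem}

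\begin{proof}
    By Proposition \ref{ArcsFinite}, $V$ is connected.  If it were not a tree then we would have a path $v_0,\ldots,v_n$ with $n\geq2$ and some $x\in|v_0|\cap|v_n|$.  Lemma \ref{Private} with $M=\{x\}$ would then make $x$ a private point of $v_1$, which is absurd.

    Now say $C\subseteq V$ is closed and $v$ and $w$ lie in different components of $C$, so we have some $u\in[v,w]\setminus C$.  As $|C|$ contains no private point of $u$, Lemma \ref{Private} shows that $|v|$ and $|w|$ lie in different components of the compact space $|C|$.  So we have relatively clopen $Z\subseteq|C|$ containing $|v|$ and disjoint from $|w|$.  For each $t\in C$, the continuum $|t|$ is either contained in $Z$ or disjoint from it.  Thus
    \[S=\{t\in C:|t|\subseteq Z\}=C\cap\bigcup_{i\in I}\mathsf{q}_i[Z\cap L_i]\]
    is closed and saturated in $C$.  Replacing $Z$ with $|C|\setminus Z$ shows that $C\setminus S$ is closed too.  As $v\in S$ and $w\notin S$, this verifies the separation property.
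\end{proof}

\section{Folding Theory for Stone Trees}

We now leave continua aside and, throughout this section, assume only that
\begin{center}
    \textbf{$V$ is a Stone tree, $o\in V$ and $\ell$ is a locally constant function on $V$.}
\end{center}
We regard $o$ as a root and order $V$ by
\[v\leq w\qquad\Leftrightarrow\qquad v\in[o,w].\]
The \emph{depth} of $w$ is the length $m$ of the path from $o$ to $w$, whose vertices we list in order as
\[o=\mathsf{a}_0(w),\ \mathsf{a}_1(w),\ \ldots,\ \mathsf{a}_m(w)=w.\]
If $w\neq o$ then we call $\mathsf{a}_{m-1}(w)$ the \emph{parent} of $w$.

\subsection{Rays and Bottlenecks}

Neither the depth nor the maps $\mathsf{a}_j$ need be continuous.  Nevertheless, we can always find places where they are.

\begin{lemma}\label{Baire}
    Let $G$ be a non-empty relatively open subset of a closed set $K\subseteq V$.  Then we have $m\in\omega$ and non-empty relatively open $U\subseteq G$ such that every vertex of $U$ has depth $m$ and $\mathsf{a}_0,\ldots,\mathsf{a}_m$ are continuous on $U$.
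\end{lemma}

\begin{proof}
    As $\sqcap$ is closed, the walks of length $m$ starting at $o$ form a compact set $W_m\subseteq V^{m+1}$.  Let $e:W_m\rightarrow V$ take each walk to its last vertex.  As $\sqcap$ is reflexive, the range of $e$ is the set $B_m$ of vertices of depth at most $m$, which is thus closed.

    The $B_m$ cover the locally compact Hausdorff space $G$.  By the Baire category theorem, there is a least $m$ such that $B_m$ contains a non-empty relatively open $U'\subseteq G$.  Then $U=U'\setminus B_{m-1}$ (where $B_{-1}=\emptyset$) is non-empty, relatively open and consists of vertices of depth $m$.  For each $u\in U$, the only walk in $W_m$ ending at $u$ is $\mathsf{a}_0(u),\ldots,\mathsf{a}_m(u)$.  So the closed continuous map $e$ restricts to a closed continuous bijection from $e^{-1}[U]$ onto $U$.  Its inverse is then continuous, as required.
\end{proof}

Our first application is a combinatorial counterpart of a fact used by Borsuk in \cite{Borsuk1954}, namely that an increasing union of arcs in a dendroid is contained in an arc.

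\begin{proposition}\label{NoRays}
    There are no rays in $V$.
\end{proposition}

\begin{proof}
    Say $(v_k)$ is a ray.  By Proposition \ref{Components}, each $K_n=\cl\{v_k:k\geq n\}$ is connected.  By compactness, we have $w\in\bigcap_{n\in\omega}K_n$.  Take $j$ for which the path from $w$ to $v_j$ is as short as possible.  This path contains no other vertex of the ray so, for all $n\geq j$,
    \[\{v_j,\ldots,v_n\}\subseteq[w,v_n]\subseteq K_n\]
    and hence $K_n=K_j$.  Every non-empty relatively open subset of $K_j$ therefore contains $v_k$, for arbitrarily large $k$.  As the depth of $v_k$ tends to infinity, this contradicts Lemma \ref{Baire}.
\end{proof}

Our second application is modelled on the work of Minc in \cite{Minc2003}.  He showed that a non-degenerate dendroid contains arbitrarily small continua which act as bottlenecks, in that they meet every arc between some pair of non-empty open sets.  In a Stone tree, a single vertex can play this role, and we also have some control over its position.

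\begin{definition}
    Let $K\subseteq V$ be closed and connected.  We call $p\in K$ a \emph{bottleneck} of $K$ if we have closed connected $A_1,A_2\subsetneqq K$, both containing $p$, such that every branch of $K$ at $p$ is contained in $A_1$ or $A_2$.
\end{definition}

\begin{lemma}\label{Bottleneck}
    Let $K\subseteq V$ be infinite, closed and connected and let $z\in V$.  If $\{v\in G:v>z\}$ is dense in some non-empty relatively open $G\subseteq K$ then $K$ has a bottleneck $p\geq z$.
\end{lemma}

\begin{proof}
    It is enough to find $p\in K$ with $p\geq z$, together with non-empty relatively open $U_1,U_2\subseteq K\setminus\{p\}$, such that no branch of $K$ at $p$ meets both $U_1$ and $U_2$.  Indeed, we can then let $A_i$ be the component of $p$ in $K\setminus U_i$.  This is a proper subset of $K$ which is closed, by Proposition \ref{Components}, and which contains every branch at $p$ that is disjoint from $U_i$.

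    Take $m$ and $U\subseteq G$ as in Lemma \ref{Baire} and let $n$ be the depth of $z$.  The vertices $v>z$ are dense in $U$, so $m>n$ and $\mathsf{a}_n$ takes the value $z$ on a dense subset of $U$.  By continuity it does so on all of $U$, i.e.~$u>z$, for all $u\in U$.

    First assume that $U$ has at least two vertices.  Let $j\leq m$ be least such that $\mathsf{a}_j$ is not constant on $U$.  Then $j>n$, so the constant value $p$ of $\mathsf{a}_{j-1}$ on $U$ satisfies $p\geq z$.  Also $p\notin U$, as $p$ has depth less than $m$.  By continuity, we have non-empty relatively open $U_1,U_2\subseteq U$ with $\mathsf{a}_j[U_1]\cap\mathsf{a}_j[U_2]=\emptyset$.  It follows that $p\in[u_1,u_2]$, for all $u_1\in U_1$ and $u_2\in U_2$.  Thus $p\in K$ and no branch at $p$ meets both $U_1$ and $U_2$.

    Now assume that $U=\{u\}$, so $u$ is isolated in $K$ and $K\setminus\{u\}$ is closed.  If $K$ has at least two branches at $u$ then the separation property partitions $K\setminus\{u\}$ into non-empty relatively clopen saturated sets $U_1$ and $U_2$, and we can take $p=u$.  Otherwise, $u$ is adjacent to exactly one other vertex $p$ of $K$.  Then $p\geq z$, as $u>z$, and $\{u\}$ is a branch of $K$ at $p$.  So we can take $U_1=\{u\}$ and $U_2=K\setminus\{u,p\}$, which is non-empty because $K$ is infinite.
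\end{proof}

\subsection{Foldings}

The maps we wish to construct are the following.

\begin{definition}
    Given finite $F\subseteq V$, an \emph{$F$-folding} of $A\subseteq V$ is a locally constant edge-preserving map $r:A\rightarrow V$ such that, for all $v\in A$,
    \[\ell(r(v))=\ell(v)\qquad\text{and}\qquad v\in F\ \Rightarrow\ r(v)=v.\]
    We call $A$ \emph{$F$-foldable} if it has an $F$-folding.
\end{definition}

We emphasise that $r$ need not take values in $A$ and that $F$ need not be contained in $A$.  So any subset of an $F$-foldable set is $E$-foldable, for all $E\subseteq F$.  Finite sets are always $F$-foldable, via the inclusion map, while any folding of a closed set has finite range.

\begin{proposition}\label{Extension}
    Every closed $F$-foldable set has an open $F$-foldable neighbourhood.
\end{proposition}

\begin{proof}
    Let $r$ be an $F$-folding of a closed set $A$.  As $V$ is compact and zero dimensional, $r$ extends to a locally constant map $s:V\rightarrow V$.  The set
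    \[P=\{v\in V:\ell(s(v))\neq\ell(v)\}\cup(F\setminus A)\]
    is closed and disjoint from $A$.  Likewise,
    \[R=\{\langle v,w\rangle\in{\sqcap}:\langle s(v),s(w)\rangle\notin{\sqcap}\}\]
    is closed and disjoint from $A\times A$.  By compactness, we have open $O\supseteq A$ with $O\cap P=\emptyset$ and $(O\times O)\cap R=\emptyset$.  Then $s|_O$ is an $F$-folding.
\end{proof}

Let us call $K\subseteq V$ an \emph{$F$-obstruction} if $K$ is closed, connected and not $F$-foldable.

\begin{corollary}\label{Minimal}
    Every $F$-obstruction contains a minimal $F$-obstruction.
\end{corollary}

\begin{proof}
    The intersection of a chain of $F$-obstructions is closed and connected.  If it were $F$-foldable then it would have an open $F$-foldable neighbourhood.  By compactness, this would contain a member of the chain, a contradiction.  So Zorn's lemma applies.
\end{proof}

The reason for keeping track of fixed vertices is that they allow us to combine foldings.  Note that the two foldings below are only required to agree at one vertex, even though their domains may have a large intersection.

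\begin{lemma}\label{Gluing}
    Let $K\subseteq V$ be closed and let $p\in K\cap F$.  Say we have relatively open $F$-foldable $O_1,O_2\subseteq K$, both containing $p$, such that every branch of $K$ at $p$ is contained in $O_1$ or $O_2$.  Then $K$ is $F$-foldable.
\end{lemma}

\begin{proof}
    Take $F$-foldings $r_1$ and $r_2$ of $O_1$ and $O_2$.  Both are locally constant and fix $p$, so we have relatively clopen $W\subseteq K$ with $p\in W\subseteq O_1\cap O_2$ on which both take the constant value $p$.

    Each component of the closed set $C=K\setminus W$ lies in a branch of $K$ at $p$ and hence in $O_1$ or $O_2$.  By Proposition \ref{Components} and compactness, $C$ is then covered by finitely many relatively clopen saturated subsets, each contained in $O_1$ or $O_2$.  Let $S_1$ be the union of those contained in $O_1$ and let $S_2=C\setminus S_1\subseteq O_2$.  Define $r:K\rightarrow V$ by
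    \[r(v)=\begin{cases}r_1(v)&\text{if }v\in W\cup S_1\\r_2(v)&\text{if }v\in W\cup S_2.\end{cases}\]
    The sets $W\cup S_1$ and $W\cup S_2$ are clopen in $K$ and the two definitions agree on their intersection $W$.  So $r$ is well-defined and locally constant, and it preserves $\ell$ and fixes $K\cap F$.  As there is no edge between $S_1$ and $S_2$, any two adjacent vertices of $K$ lie together in $W\cup S_1$ or in $W\cup S_2$.  Thus $r$ is also edge-preserving.
\end{proof}

\subsection{Finite Retracts}

At a bottleneck, we can now pass from an obstruction to a smaller one, at the price of fixing more vertices.  The remaining task is to show that this can not go on forever, which we do by forcing the new vertices to lie along a ray.

Accordingly, fix finite $F\subseteq V$ and, for each $z\in V$, let
\[F_z=F\cup[o,z].\]
We call $z$ \emph{critical} if there is an $F_z$-obstruction which is $F_y$-foldable, for all $y<z$.

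\begin{lemma}\label{Critical}
    For every critical $z$, we have some critical $z'>z$.
\end{lemma}

\begin{proof}
    By Corollary \ref{Minimal}, we have a minimal $F_z$-obstruction $K$ which is $F_y$-foldable, for all $y<z$.  Being an obstruction, $K$ is infinite.  Setting $K^+=\{v\in K:v\geq z\}$, we first claim that
    \begin{equation}\label{Dense}
        K\setminus F_z\subseteq\cl(K^+).
    \end{equation}
    If $z=o$ then $K=K^+$ and there is nothing to prove.  Otherwise let $y$ be the parent of $z$, so $F_z=F_y\cup\{z\}$.  As $K$ is $F_y$-foldable, the relatively open set $O_2=K\setminus\{z\}$ is $F_z$-foldable.  In particular, $z\in K$.  If $y\notin K$ then again $K=K^+$, as $K$ is connected, so we may assume that $y\in K$.

    In this case $K^+$ is the branch of $K$ at $y$ containing $z$, and all the other branches at $y$ lie in $O_2$.  By Proposition \ref{Components}, the closed set $A=\cl(K^+)\cup\{y\}$ is connected.  If $A\neq K$ then $A$ is $F_z$-foldable, by the minimality of $K$, and Proposition \ref{Extension} yields relatively open $F_z$-foldable $O_1\subseteq K$ containing $A$.  But then Lemma \ref{Gluing}, applied at $y\in F_z$, shows that $K$ is $F_z$-foldable, a contradiction.  Thus $A=K$, which proves \eqref{Dense}.

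    Now $G=K\setminus F_z$ is non-empty and relatively open in $K$.  As $z\notin G$, \eqref{Dense} implies that $\{v\in G:v>z\}$ is dense in $G$.  By Lemma \ref{Bottleneck}, $K$ has a bottleneck $p\geq z$, as witnessed by some closed connected $A_1,A_2\subsetneqq K$.  If these were both $F_p$-foldable then $K$ would be too, by Proposition \ref{Extension} and Lemma \ref{Gluing}.  This is impossible, as $F_z\subseteq F_p$, so some $A_i$ is an $F_p$-obstruction.

    Let $z'$ be the least vertex of $[o,p]$ for which this $A_i$ is an $F_{z'}$-obstruction.  Then $z'$ is critical.  By the minimality of $K$, the set $A_i$ is $F_z$-foldable and hence $F_y$-foldable, for all $y\leq z$.  As $z\in[o,p]$, it follows that $z'>z$.
\end{proof}

\begin{theorem}\label{FiniteRetract}
    For every finite $F\subseteq V$, we have a locally constant edge-preserving retraction $r$ of $V$ onto a finite connected set $Q\supseteq F$ such that $\ell\circ r=\ell$.
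\end{theorem}

\begin{proof}
    If $V$ were not $F_o$-foldable then $o$ would be critical.  Lemma \ref{Critical} would then yield an infinite sequence $o=z_0<z_1<z_2<\ldots$, and $\bigcup_{n\in\omega}[o,z_n]$ would form a ray, contradicting Proposition \ref{NoRays}.  So we have an $F$-folding $s$ of $V$.

    As $s$ has finite range, it has only finitely many distinct powers.  Some positive power $r$ of $s$ is therefore idempotent, i.e.~a retraction onto the finite set $Q=r[V]$.  This $r$ is again an $F$-folding, so $F\subseteq Q$, and $Q$ is connected because $V$ is connected and $r$ is edge-preserving.
\end{proof}

\section{Dendroids}

\subsection{Small Retractions}

When $V$ is a component graph, the fibres of the map in Theorem \ref{FiniteRetract} define a finite cover of the dendroid.  Each member of this cover contains a distinguished subcontinuum, and two members intersect precisely when their distinguished subcontinua do.  In other words, the graph of the cover is realised inside the dendroid, which is just what we need to answer Knaster's question.

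\begin{theorem}\label{SmallRetractions}
    For every dendroid $X$ and $\varepsilon>0$, we have a subtree $T\subseteq X$ and a continuous retraction $\rho:X\rightarrow T$ such that $d(\rho(x),x)<\varepsilon$, for all $x\in X$.  Moreover, $T$ can be chosen to contain any given subtree $S\subseteq X$.
\end{theorem}

\begin{proof}
    By Proposition \ref{CoversExist}, we have a bipartite overlapping cover $(L_i)_{i\in I}$ of mesh less than $\varepsilon/2$.  Its component graph $V$ is a Stone tree, by Theorem \ref{ComponentTree}, and Proposition \ref{ArcsFinite} yields finite $F\subseteq V$ with $S\subseteq|F|$.  Take $r$ and $Q\supseteq F$ as in Theorem \ref{FiniteRetract}, where $\ell$ is the labelling of $V$.  For each $q\in Q$, let
    \[X_q=|r^{-1}\{q\}|.\]
    These closed sets cover $X$.  As $r$ fixes $q$ and preserves labels,
    \begin{equation}\label{Sandwich}
        |q|\subseteq X_q\subseteq L_{\ell(q)}.
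    \end{equation}
    As $r$ is edge-preserving, for all $q,q'\in Q$,
    \begin{equation}\label{SameGraph}
        X_q\cap X_{q'}\neq\emptyset\qquad\Leftrightarrow\qquad q\adj q'.
    \end{equation}
    A tree has no three distinct pairwise adjacent vertices, so each point of $X$ lies in $X_q$ for at most two $q\in Q$.

    As $Q$ is finite and connected, $|Q|$ is a continuum containing $S$.  So we have a subtree $T\subseteq|Q|$ which contains $S$ and meets $|q|$, for every $q\in Q$.  For all $q\in Q$ and all $q'\in Q\setminus\{q\}$ adjacent to $q$, let
    \[T_{qq'}=T\cap(|q|\cup|q'|)\qquad\text{and}\qquad T_q=T\cap\bigcup\{|t|:t\in Q\text{ and }t\adj q\}.\]
    Each of these is a non-empty intersection of $T$ with a subcontinuum of the dendroid $X$.  They are thus subtrees and hence absolute retracts.  We claim that
    \begin{equation}\label{OnTree}
        T\cap X_q\subseteq T_q\qquad\text{and}\qquad T\cap X_q\cap X_{q'}\subseteq T_{qq'}.
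    \end{equation}
    Indeed, any $x\in T$ lies in $|t|\subseteq X_t$, for some $t\in Q$.  If $x\in X_q$ then $t\adj q$, by \eqref{SameGraph}.  If also $x\in X_{q'}$ then $t\in\{q,q'\}$, as $x$ lies in at most two members of the cover.

    We now define $\rho$ in two stages.  For each pair $\{q,q'\}$ of distinct adjacent vertices of $Q$, \eqref{OnTree} allows us to extend the identity on $T\cap X_q\cap X_{q'}$ to a continuous map from $X_q\cap X_{q'}$ to $T_{qq'}$.  These overlaps are disjoint for distinct pairs.  Together with the identity on $T$, the extensions thus define a continuous map $\rho$ on the closed set
    \[Z=T\cup\bigcup_{q\neq q'}(X_q\cap X_{q'}).\]
    Any point of $Z\cap X_q$ lies either in $T$ or in $X_q\cap X_{q'}$, for some $q'\neq q$.  As $T_{qq'}\subseteq T_q$, it follows from \eqref{OnTree} that $\rho[Z\cap X_q]\subseteq T_q$.  So we can further extend $\rho|_{Z\cap X_q}$ to a continuous map from $X_q$ to $T_q$.  These extensions agree on the overlaps, as the overlaps lie in $Z$, and so they combine to give a continuous retraction $\rho:X\rightarrow T$.

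    Finally, if $x\in X_q$ then $\rho(x)\in|t|$, for some $t\adj q$.  By \eqref{Sandwich}, $x\in L_{\ell(q)}$ and $\rho(x)\in L_{\ell(t)}$.  These two sets intersect and have diameter less than $\varepsilon/2$, so $d(\rho(x),x)<\varepsilon$.
\end{proof}

Any continuum with arbitrarily small retractions onto finite trees is tree-like, and subcontinua of a tree-like continuum always have connected intersection.  So we immediately obtain the following characterisation.

\begin{corollary}
    An arcwise connected continuum is a dendroid if and only if its identity map is a uniform limit of retractions onto finite trees.
\end{corollary}

\subsection{Inverse Limits}

Because the tree in Theorem \ref{SmallRetractions} can be made to contain any given subtree, the retractions can also be arranged coherently.  Below we use $d$ for the uniform distance between maps as well.

\begin{theorem}\label{InverseLimit}
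    Every dendroid $X$ has subtrees $T_0\subseteq T_1\subseteq\ldots$ and retractions $\pi_n:X\rightarrow T_n$ converging uniformly to the identity such that $\pi_m\circ\pi_n=\pi_m$ whenever $m\leq n$.  Consequently, $X$ is homeomorphic to the inverse limit of the $T_n$ under the retractions $\pi_n|_{T_{n+1}}$.
\end{theorem}

\begin{proof}
    Using Theorem \ref{SmallRetractions} and uniform continuity, recursively choose increasing subtrees $T_n$ and retractions $\rho_n:X\rightarrow T_n$ such that $d(\rho_n,\mathrm{id}_X)\leq2^{-n}$ and, for all $m<n$,
    \[d(\rho_m\circ\ldots\circ\rho_{n-1}\circ\rho_n,\ \rho_m\circ\ldots\circ\rho_{n-1})\leq2^{-n}.\]
    Then $\pi_m=\lim_n\rho_m\circ\ldots\circ\rho_n$ exists as a uniform limit and $d(\pi_m,\mathrm{id}_X)\leq2^{1-m}$.  Each of these compositions is a retraction onto $T_m$ and hence so is $\pi_m$.  For $m<n$, we have $\pi_m=\rho_m\circ\ldots\circ\rho_{n-1}\circ\pi_n$, which yields $\pi_m\circ\pi_n=\pi_m$.

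    It follows that $x\mapsto(\pi_n(x))_{n\in\omega}$ maps $X$ continuously into the inverse limit.  This map is injective, as $\pi_n(x)\rightarrow x$, and has dense range, as each $\pi_n$ maps onto $T_n$.  By compactness, it is a homeomorphism.
\end{proof}

\subsection{Fixed Points}

A space has the \emph{fixed point property} if each of its continuous self-maps fixes some point.  In general this property does not pass to products, cones or hyperspaces.  However, small retractions do, and they have long been used to obtain fixed points in this way for fans and smooth dendroids -- see \cite{Fugate1971a}, \cite{Fugate1971b} and \cite{Nadler1978}.  The same well-known argument now applies to all dendroids.

Let $2^X$ denote the space of non-empty closed subsets of a continuum $X$ with the Hausdorff metric, and let $C(X)$ denote the subspace of subcontinua.

\begin{theorem}\label{FixedPoints}
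    For every dendroid $X$, the hyperspaces $2^X$ and $C(X)$ and the cone over $X$ have the fixed point property.  So does every product of dendroids.
\end{theorem}

\begin{proof}
    Say $Y$ is a compact metric space with continuous maps $\sigma_n:Y\rightarrow Y_n\subseteq Y$ converging uniformly to the identity, where each $Y_n$ has the fixed point property.  For any continuous $f:Y\rightarrow Y$, we then have $y_n\in Y_n$ with $\sigma_n(f(y_n))=y_n$, and any cluster point of $(y_n)$ is fixed by $f$.  Thus $Y$ has the fixed point property.  This applies in particular when each $Y_n$ is a compact absolute retract.

    Take $T_n$ and $\pi_n$ as in Theorem \ref{InverseLimit}.  The maps $A\mapsto\pi_n[A]$ converge uniformly to the identity and take $2^X$ to $2^{T_n}$ and $C(X)$ to $C(T_n)$.  By \cite{Wojdyslawski1939}, both hyperspaces of a locally connected continuum are absolute retracts, so $2^X$ and $C(X)$ have the fixed point property.  Likewise, the $\pi_n$ induce maps from the cone over $X$ to the cones over the $T_n$, and from any finite product of dendroids to products of their subtrees.  These again converge uniformly to the identity, and their ranges are contractible compact polyhedra and hence absolute retracts.

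    Lastly, let $f$ be a continuous self-map of an arbitrary product of dendroids.  For each finite set $J$ of coordinates, consider the closed set of points $x$ such that $x$ and $f(x)$ agree on $J$.  Freezing the coordinates outside $J$ and applying the finite case shows that this set is non-empty.  By compactness, these sets have a common point, which is then fixed by $f$.
\end{proof}

\end{document}
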